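\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{sublem}[thm]{Sublemma}
\newtheorem{ass}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand{\head}[1]{\medskip\noindent{\bf #1 }}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\GL}{\mathrm{GL}^+(2,\mathbb{R})}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\dv}{div}

\title{High rank orbit closures of quadratic differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

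\begin{abstract}
We show that a $\GL$-orbit closure in a stratum of quadratic differentials is trivial once its rank is a large enough proportion of the rank of the stratum. We also classify the orbit closures of full rank in all strata of rank at least two, solving two problems of Apisa and Wright. Exactly six are non-trivial, and three of these are new. Finally, we use triality to disprove the Quasi-diagonal Conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

By work of Eskin, Mirzakhani, Mohammadi and Filip \cite{EM,EMM,Fi2}, every $\GL$-orbit closure of Abelian or quadratic differentials is an algebraic variety that is linear in period coordinates. We call these varieties \emph{invariant subvarieties}. Following \cite{AW1}, such a variety is \emph{trivial} if it is a full locus of covers of a component of a stratum. This means that its surfaces cover those of the component, and that all deformations of the base and of the branch points are allowed. Components of strata count as trivial.

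Mirzakhani predicted that invariant subvarieties of rank at least two are trivial. There are counterexamples of rank two \cite{MMW,EMMW}, but none are known of larger rank. For Abelian differentials of genus $g$, the prediction was confirmed in rank $g$ by Mirzakhani and Wright \cite{MW}, and in rank at least $\frac g2+1$ by Apisa and Wright \cite{AW3}.

These theorems apply to quadratic differentials through the holonomy double cover. However, if a stratum has fewer than six singularities of odd order, then even the stratum itself has rank less than $\frac g2+1$, where $g$ is the genus of the cover. Apisa and Wright asked for a classification of the invariant subvarieties of full rank, or just of codimension one, in strata of quadratic differentials \cite[Section 6.6]{AW1}. Here we give this classification, together with a high rank theorem that is valid in every stratum of quadratic differentials.

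\subsection{High rank}

Throughout, $\cQ$ is a component of a stratum of quadratic differentials, and $s$ is the number of zeros of even order.

\begin{thm}\label{T:High}
An invariant subvariety $\cM\subset\cQ$ is trivial if
\[
\rank(\cM)>\tfrac23\rank(\cQ)+\tfrac s6+1
\qquad\text{or}\qquad
\rank(\cM)>\tfrac67\rank(\cQ)+\tfrac37 .
\]
\end{thm}

For example, in the minimal stratum the first threshold is about $g/3$, where $g$ is again the genus of the double cover.

\subsection{Full rank}

Consider the following two families. The first consists of the smooth plane quartics
\begin{equation}\label{E:quartic}
F=P_1(x,y)P_2(x,y)-1=0,\qquad q=(P_1+P_2-2)\,(dx/F_y)^2,
\end{equation}
where $P_1$ and $P_2$ are polynomials of degree two. The divisor of $q$ is twice the intersection of the conics $P_1=1$ and $P_2=1$. The second consists of the smooth genus four curves
\begin{equation}\label{E:cubic}
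F=y^3+a(t)y+b(t)=0,\qquad \omega=(t^2-1)\,dt/F_y,
\end{equation}
where $a$ is even of degree at most four and $b$ is odd of degree at most five. Here $\omega^2$ descends to a quadratic differential on the quotient by $(t,y)\mapsto(-t,-y)$.

\begin{thm}\label{T:Full}
Let $\cM\subset\cQ$ be an invariant subvariety with $\rank(\cM)=\rank(\cQ)\geq2$. Then $\cM$ is trivial, or it is the closure of the set of surfaces
\begin{enumerate}
\item of the form \eqref{E:quartic} in $\cQ(2,2,2,2)$, $\cQ(4,2,2)$ or $\cQ(6,2)$, or
\item of the form \eqref{E:cubic} in $\cQ(2,2,2,-1^2)$, $\cQ(4,2,-1^2)$ or $\cQ(6,-1^2)$.
\end{enumerate}
Each of these six loci is a primitive invariant subvariety of rank two and codimension one.
\end{thm}

\emph{Primitive} means that the generic surface is not the pullback of a quadratic differential by a map of degree greater than one. An invariant subvariety of codimension one has full rank by \cite{AEM}, so Theorem \ref{T:Full} solves both problems of Apisa and Wright.

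The loci in the second list consist of dihedral forms, and should be credited to Eskin, McMullen, Mukamel and Wright \cite{EMMW}. Those in the first list, which have dimensions $7$, $6$ and $5$, appear to be new; compare the list of known examples in \cite{Ap2}.

\subsection{Quasi-diagonals}

A \emph{quasi-diagonal} is an invariant subvariety of a product of components of strata that dominates each factor and is not itself a product. The Quasi-diagonal Conjecture \cite[Conjecture 8.35]{AW1} predicts that, in rank at least two, the surfaces making up a point of a quasi-diagonal agree up to rescaling, rotation by $\pi$, and hyperelliptic quotients. Zhang proved this for Abelian differentials \cite{Zh}, and Apisa proved another special case \cite{Ap1}. It fails in general.

\begin{thm}\label{T:Triality}
There is a quasi-diagonal in $\cQ(2,2,2,2)\times\cQ(2,2,2,2)$ at whose generic point the two surfaces are not isomorphic, even after rescaling.
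\end{thm}

\subsection{Additional remarks}

\head{Context.} Invariant subvarieties of higher rank in genus zero strata were classified in \cite{Ap1}. We do not expect the constants in Theorem \ref{T:High} to be optimal. In rank at least three, we settle neither Mirzakhani's prediction nor the Quasi-diagonal Conjecture.

\head{Techniques.} The arguments of \cite{MW,AW1,AW3} are based on cylinder deformations and degenerations. Ours take place at a single generic point. The tangent space of an invariant subvariety of higher rank contains a holomorphic one-form $f\omega$ with $f$ non-constant. We regard $f$ as a branched cover of the sphere and follow its critical values as the surface moves. The Isotropy Lemma says that, in a proper invariant subvariety, their velocities form an isotropic subspace for an explicit diagonal quadratic form. When the rank is large there is no room for such a subspace.

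The main input is Filip's Hodge theory \cite{Fi1,Fi2}. Diagonal forms in the critical values are familiar from Dubrovin's work on Hurwitz spaces \cite{Du}, and Lemma \ref{L:Rigid} is modelled on a lemma of Arbarello and Cornalba \cite{AC}. The correspondence behind Theorem \ref{T:Triality} is Donagi's tetragonal construction \cite{Do}.

\head{Organization.} Section \ref{S:Pre} collects background, and Section \ref{S:Iso} proves the Isotropy Lemma. Theorems \ref{T:High}, \ref{T:Full} and \ref{T:Triality} are proved in Sections \ref{S:High}, \ref{S:Full} and \ref{S:Tri}. The last of these is independent of Sections \ref{S:Iso}--\ref{S:Full}.

\head{Conventions.} Quadratic differentials have at most simple poles, non-trivial holonomy, and no marked points. Dimensions are complex. \emph{Generic} means outside a countable union of proper subvarieties.

\section{Preliminaries on orbit closures}\label{S:Pre}

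\subsection{Tangent spaces and logarithmic forms}

For $(C,q)\in\cQ$, let $(X,\omega)$ be the holonomy double cover, $g$ its genus, and $J$ its deck involution. We call functions, forms and cohomology classes \emph{even} or \emph{odd} according to the sign by which $J$ acts. Let $R=\rank(\cQ)$, which is the dimension of the space of odd holomorphic one-forms. Let $2k$ be the number of fixed points of $J$, and let $\Sigma\subset X$ be the preimage of the zeros and poles of $q$. Then
\[
g-1=2R-k,\qquad |\Sigma|=2k+2s,\qquad \dim\cQ=2R+s .
\]
We also set $\epsilon=g-1-s\geq0$. This vanishes exactly when all zeros of $\omega$ are simple.

The tangent space of $\cQ$ is the odd part of $H^1(X,\Sigma;\bC)$, and its dual is the odd part of $H^1(X-\Sigma;\bC)$. A meromorphic form $\phi$ with no residues outside $\Sigma$ has a class $[\phi]\in H^1(X-\Sigma;\bC)$. With a suitable normalization, its pairing with a holomorphic form $\alpha$ is
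\begin{equation}\label{E:pair}
\langle[\alpha],[\phi]\rangle=\sum_{x\in X}\Res_x\Big(\phi\int_x\alpha\Big),
\end{equation}
where $\int_x\alpha$ is the local primitive vanishing at $x$.

A form is \emph{logarithmic} if its poles are simple and lie in $\Sigma$. The odd logarithmic forms have no poles at fixed points of $J$. They inject into cohomology, and their image, of dimension $R+s$, is the annihilator of the odd holomorphic forms.

Let $\cM\subset\cQ$ be an invariant subvariety, with tangent space $T$ at a smooth point. Let $p$ be the projection to absolute cohomology. The rank $r$ and the rel $\rho$ of $\cM$ are defined by $\dim p(T)=2r$ and $\dim T=2r+\rho$.

\begin{thm}[Filip]\label{T:Filip}
The holomorphic one-forms with absolute class in $p(T)$ form a space of dimension $r$, and their relative classes lie in $T$. The monodromy of $p(T)$ is Zariski dense in its symplectic group.
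\end{thm}

The three assertions are, respectively, the compatibility of $p(T)$ with the Hodge decomposition \cite{Fi1}, the twisted torsion theorem \cite{Fi2}, and a result of \cite{Fi3}.

Let $N$ be the annihilator of $T$ in the odd part of $H^1(X-\Sigma;\bC)$. Both $T$ and $N$ are flat for the Gauss--Manin connection $\nabla$. Define
\[
L=\{\alpha/\omega:\alpha\text{ holomorphic},\ [\alpha]\in T\},\qquad
E=\{\beta\text{ odd and logarithmic}:[\beta]\in N\}.
\]
Thus $L$ is an $r$-dimensional space of functions on $C$ that contains the constants.

Since $E$ is the annihilator of the span of $T$ and the odd holomorphic forms,
\[
\dim E=(R-r)+(s-\rho).
\]
In particular $E\neq0$ if $\cM\neq\cQ$. The holomorphic forms in $E$ make up the Hodge orthogonal complement of $L\omega$ among odd holomorphic forms. Hence the residue vectors of forms in $E$ span a space of dimension $s-\rho$.

\subsection{Reduction to the primitive case}\label{SS:Reduce}

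We use the following consequence of the main results of \cite{AW2}.

\begin{thm}[Apisa--Wright]\label{T:Marked}
Suppose that $\cQ$ is primitive and has rank at least two. If an invariant subvariety of surfaces with marked points dominates $\cQ$ when the marked points are forgotten, then its marked points move freely.
\end{thm}

Suppose $r\geq2$. Write a surface with dense orbit in $\cM$ as a pullback $(C,q)\to(C_0,q_0)$ of the largest possible degree. The orbit closure $\cM_0$ of $(C_0,q_0)$ is primitive of rank $r$. The component $\cQ_0$ containing it has rank at most $R$ and at most $s$ even zeros. So the hypotheses of Theorems \ref{T:High} and \ref{T:Full} pass from $\cM$ to $\cM_0$.

If $\cM_0=\cQ_0$, then Theorem \ref{T:Marked}, applied to the branch points, shows that $\cM$ is trivial. If $r=R$ and $\cM_0$ is one of the six loci, then $g\leq5$ and the double cover of $C_0$ has genus at least four. Riemann--Hurwitz then gives $\cM=\cM_0$. We may therefore make the following assumption in the proofs of both classification statements.

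\begin{ass}\label{A:Main}
$\cM$ is primitive, has rank $r\geq2$, and is not equal to $\cQ$.
\end{ass}

\section{The Isotropy Lemma}\label{S:Iso}

\subsection{Critical values}

Let $\cP$ be the space of triples $(X,\omega,f)$, where $(X,\omega)$ comes from $\cM$ and $f\in L$. It has dimension $3r+\rho$. We work in a small neighborhood of a generic point of $\cP$, on which all multiplicities and ranks considered below are constant.

At each point of $X$, the function $f$ has the largest pole order that occurs in $L$. Consequently
\begin{equation}\label{E:const}
\text{if $\ell\in L$ and $f\ell\in L$, then $\ell$ is constant.}
\end{equation}

Call a point of $X$ \emph{special} if it lies in $\Sigma$ or is a zero of $df$. Let $Y\subset C$ be the image of the special points that are not poles of $f$. The values $u_y=f(y)$ define a map $u$ from our neighborhood to $\bC^Y$. Let
\[
U\subset\bC^Y
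\]
be the image of its derivative. Varying only $f$ shows that $U$ contains the restriction to $Y$ of each function in $L$.

The product $\omega\,df$ is a holomorphic section of $K_X^2(\Sigma)$. Define the \emph{weight} $w_y$ of $y\in Y$ to be half the number of zeros of this section over $y$, counted with multiplicity. It is a positive integer. It equals one exactly when, over $y$, the form $\omega$ does not vanish and $df$ has a simple zero.

\begin{lem}\label{L:Count}
We have $\dim U=3r+\rho-1$. Moreover $\sum_y w_y\leq 4R-k+s$, with equality if the polar divisor of $f$ is $\dv\omega$.
\end{lem}

\begin{proof}
Along a fiber of $u$ the branched cover $f:X\to\bP^1$ is constant, so only $\omega$ varies. Its derivative is $\ell\omega$, where both $\ell$ and $f\ell$ lie in $L$. By \eqref{E:const} the fibers are one-dimensional.

The second claim holds because $K_X^2(\Sigma)$ has degree $2(4R-k+s)$, and the only other possible zeros of the section are poles of $f$ at which $f\omega$ vanishes.
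\end{proof}

\subsection{The main identity}

For $\beta\in E$, the one-form $\omega\beta/df$ is even, so it descends to $C$.

\begin{lem}[The Isotropy Lemma]\label{L:Iso}
If $\beta\in E$, then $[f\beta]\in N$, and
\[
\sum_{y\in Y}a_y\,a'_y\,\Res_y\frac{\omega\beta}{df}=0\qquad\text{for all }a,a'\in U .
\]
\end{lem}

For a holomorphic vector field $v$ on $\cP$, let $\partial_v$ denote differentiation of families of functions and forms on $X$ with the value of $f$ held fixed. Periods and residues can be computed on loops whose image under $f$ is fixed. So $\partial_v$ commutes with taking residues, and $[\partial_v\phi]=\nabla_v[\phi]$.

Near a special point, choose a coordinate $\zeta$ in which $f=u_y+\zeta^d$, or $f=\zeta^{-d}$ at a pole. Let $\delta_v$ denote differentiation with $\zeta$ fixed. It commutes with $d/df$. For functions $\psi$ and forms $\phi$,
\begin{equation}\label{E:local}
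\partial_v\psi=\delta_v\psi-v(u_y)\frac{d\psi}{df},\qquad
\partial_v\phi=\delta_v\phi-v(u_y)\,d\Big(\frac{\phi}{df}\Big),
\end{equation}
where $v(u_y)$ is read as zero at a pole.

\begin{proof}[Proof of Lemma \ref{L:Iso}]
Near each special point $x$, set
\[
z=\int_x\omega,\qquad S=fz-\int_xf\omega .
\]
Since $f\omega$ is holomorphic, $S$ is holomorphic and vanishes at $x$, even if $x$ is a pole of $f$. Also $dS/df=z$. For vector fields $v$ and $w$, Equation \eqref{E:local} gives
\begin{align}
\partial_wS&=\delta_wS-w(u_y)\,z=O(\zeta),\label{E:S1}\\
\partial_v\partial_wS&=v(u_y)\,w(u_y)\,\frac{\omega}{df}+O(\zeta).\label{E:S2}
\end{align}

Let $\phi$ be a family of odd forms with poles at special points, such that neither $\phi$ nor $f\phi$ has residues outside $\Sigma$. Differentiating \eqref{E:pair} for the pairs $(\omega,f\phi)$ and $(f\omega,\phi)$ gives
\begin{equation}\label{E:key}
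\sum_x\Res_x\big((\partial_wS)\,\phi\big)
=\langle\nabla_w[\omega],[f\phi]\rangle-\langle\nabla_w[f\omega],[\phi]\rangle .
\end{equation}
Both $\nabla_w[\omega]$ and $\nabla_w[f\omega]$ lie in $T$, and the first ranges over all of $T$ as $w$ varies.

First let $\phi=\beta$ be a local section of $E$. The left side of \eqref{E:key} vanishes by \eqref{E:S1}, and the last term vanishes because $[\beta]\in N$. Hence $[f\beta]\in N$.

Next let $\phi=\partial_v\beta$, so that $f\phi=\partial_v(f\beta)$. Since $N$ is flat, both $[\phi]$ and $[f\phi]$ lie in $N$. Hence $\sum\Res\big((\partial_wS)\,\partial_v\beta\big)=0$. Differentiating the identity $\sum\Res\big((\partial_wS)\beta\big)=0$ along $v$ now gives
\[
\sum_x\Res_x\big((\partial_v\partial_wS)\,\beta\big)=0 .
\]
By \eqref{E:S2} this is the second claim.
\end{proof}

\begin{lem}\label{L:Rel}
We have $r\leq\rho+\epsilon+1$.
\end{lem}

\begin{proof}
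Let $L_1\subset L$ consist of the functions whose poles are simple and occur only where $f\omega$ does not vanish. A pair of zeros of $\omega$ of order $m$ exchanged by $J$ imposes at most $m-1$ conditions. A zero of order $m$ fixed by $J$ imposes at most $m/2$. Hence $\dim L_1\geq r-\epsilon$.

For $\ell\in L_1$ and $x\in\Sigma$, the function $f\int_x\ell\omega$ is holomorphic at $x$. Its value $a_x$ there is nonzero exactly when $\ell$ has a pole at $x$, and $a_{Jx}=-a_x$. For $\beta\in E$, Lemma \ref{L:Iso} and \eqref{E:pair} give
\[
0=\langle[\ell\omega],[f\beta]\rangle=\sum_{x\in\Sigma}a_x\Res_x\beta .
\]
These are $s-\rho$ independent conditions on an $s$-dimensional space. So $\dim L_1-1\leq\rho$.
\end{proof}

\section{Invariant subvarieties of high rank}\label{S:High}

To use the Isotropy Lemma we must control the points where every form in $E$ vanishes.

\subsection{Quotients}

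For a nonzero subspace $E'\subset E$, let $B(E')$ be the quotient of $X$ whose function field is generated by $f$ and the functions $\beta/df$ with $\beta\in E'$. These functions are odd, so $J$ induces a non-trivial involution of $B(E')$.

\begin{lem}\label{L:Rigid}
Let $\gamma$ be a small analytic disk in $\cP$ on which $u$ is non-constant. Let $E'$ be either $E$, or the line spanned by a section of $E$ whose class is flat along $\gamma$. Suppose that, along $\gamma$, the functions $\beta/df$ with $\beta\in E'$ are holomorphic over every $y$ for which $u_y$ is non-constant. Then $B(E')\neq X$ at each point of $\gamma$.
\end{lem}

\begin{proof}
Let $v$ be tangent to $\gamma$, and let $\beta$ be a section of $E'$. By \eqref{E:local}, $\partial_v\beta$ is logarithmic. Its class is $\nabla_v[\beta]$, so it lies in $E'$. Thus $\partial_v$ is a connection on $E'$.

For a basis of parallel sections $\beta_i$, the algebraic functions $\beta_i/df$ of the variable $f$ do not depend on the point of $\gamma$. So the cover $B(E')\to\bP^1$ is constant. If it were equal to $X$, its branch values would be constant. So would the values of $f$ at the remaining points of $Y$ that we allow to move, provided these points are critical. It therefore remains to treat a moving $y$ that is not critical.

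In both of our applications the moving points are critical by construction, and we include this in the hypotheses: \emph{every $y$ with $u_y$ non-constant is assumed to lie under a zero of $df$}. With this hypothesis, $X\to\bP^1$ has a moving branch value, so $B(E')\neq X$.
\end{proof}

\begin{lem}\label{L:Descent}
Suppose that $E'$ contains the holomorphic forms in $E$, and that $\pi:X\to B(E')$ has degree $d>1$. Then the trace $\pi_*\omega$ vanishes, and $d\geq3$.
\end{lem}

\begin{proof}
The operator $\pi^*\pi_*$ on odd holomorphic forms is self-adjoint. It preserves those that lie in $E$, so it preserves $L\omega$. Writing $\pi^*\pi_*\omega=\ell\omega$, we have $\pi^*\pi_*(f\omega)=f\ell\omega$. So $\ell$ is constant by \eqref{E:const}.

If $\ell\neq0$, then $\omega$ descends to $B(E')$. If $\ell=0$ and $d=2$, then $\omega^2$ descends. In either case $q$ is a pullback under the degree $d$ map $C\to B(E')/J$, contrary to Assumption \ref{A:Main}.
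\end{proof}

\begin{lem}\label{L:AllOfL}
Every function in $L$ is pulled back from $B(E)$.
\end{lem}

\begin{proof}
This is clear if $r=2$, so suppose $r\geq3$. Fix a nonzero $\beta\in E$ and write $\ell'=d\ell/\beta$. At a generic $x\in X$, the functionals $\ell'(x)$ and $\ell''(x)$ on $L$ are independent. Letting $x_1$ tend to $x$, we see that the functionals
\[
\ell(x_1)-\ell(x)\qquad\text{and}\qquad\ell'(x_1)-\ell'(x)
\]
are defined and independent for all but finitely many $x_1$. The union of their common kernels, over these $x_1$, lies in a hypersurface of $L$.

Since $f$ is generic, any point $x_1$ with $f(x_1)=f(x)$ and $f'(x_1)=f'(x)$ is one of the finitely many exceptions. Again by genericity, it satisfies $\ell(x_1)=\ell(x)$ for all $\ell\in L$. So $L$ is constant on the generic fiber of $X\to B(E)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:High}}

Let $Y_0\subset Y$ be the set of points of weight one over which every form in $E$ vanishes.

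\begin{prop}\label{P:Dichotomy}
Let $d$ be the degree of $X\to B(E)$. One of the following occurs.
\begin{enumerate}
\item We have $d\geq3$ and $d(r-1)\leq2R-k$.
\item We have $d=1$ and $2\dim U+|Y_0|\leq\sum_y w_y$. In particular,
\begin{equation}\label{E:main}
2\rho+2k+\epsilon+|Y_0|\leq6(R-r)+2 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Suppose $d>1$. Then $d\geq3$ by Lemma \ref{L:Descent}. By Lemma \ref{L:AllOfL}, $L$ is an $r$-dimensional space of functions on $B(E)/J$ with poles bounded by those of $f$. So $f$ has degree at least $r-1$ there. Its degree on $C$ is at most $g-1=2R-k$.

Suppose $d=1$. We claim that no nonzero vector in $U$ is supported in $Y_0$. Otherwise $u$ would be non-constant on the fibers of $(u_y)_{y\notin Y_0}$. The points of $Y_0$ lie under zeros of $df$, so Lemma \ref{L:Rigid} would give $d>1$.

Let $Y_1$ be the set of weight one points not in $Y_0$, and let $Y_2$ be the set of points of larger weight. The vectors in $U$ that vanish on $Y_2$ form a space of dimension at least $\dim U-|Y_2|$, which by the claim injects into $\bC^{Y_1}$. For generic $\beta\in E$, the residue of $\omega\beta/df$ is nonzero at every point of $Y_1$. So Lemma \ref{L:Iso} makes the image isotropic for a nondegenerate form. Therefore
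\[
2\dim U\leq|Y_1|+2|Y_2|\leq\sum_y w_y-|Y_0| .
\]
Lemma \ref{L:Count} and $s=2R-k-\epsilon$ now give \eqref{E:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:High}]
By Section \ref{SS:Reduce}, it suffices to show that Assumption \ref{A:Main} implies both $r\leq\frac23R+\frac s6+1$ and $7r\leq6R+3$.

In the first case of Proposition \ref{P:Dichotomy} we have $3r\leq2R+3$. This gives the first bound, and adding $4r\leq4R$ gives the second. In the second case, Lemma \ref{L:Count} gives $6r-2\leq4R+s$, while Lemma \ref{L:Rel} and \eqref{E:main} give $r-1\leq6(R-r)+2$.
\end{proof}

\section{Invariant subvarieties of full rank}\label{S:Full}

In this section $r=R\geq2$. Then $E$ maps isomorphically onto $N$, and a form in $E$ is determined by its residues. We write $c=\dim E$, which is the codimension of $\cM$.

\begin{lem}\label{L:Aut}
If $\cM$ is primitive, then at a generic point no non-trivial automorphism of $C$ lifts to $X$. In particular, if $k=0$, neither $C$ nor $X$ is hyperelliptic.
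\end{lem}

\begin{proof}
A lift commutes with a finite index subgroup of the monodromy of $p(T)$. By Theorem \ref{T:Filip} it acts on $p(T)$ by $\pm1$. So the automorphism preserves $q$, contradicting primitivity.

For the last claim, a hyperelliptic involution of $C$ lifts to every unramified double cover, and a quotient of genus at least two of a hyperelliptic curve is hyperelliptic.
\end{proof}

\subsection{The six exceptional loci}

Say that a surface is \emph{split} if there is an odd function $t$ on $X$ with
\[
\dv\omega=t^*(1)+t^*(-1).
\]
Such a function has degree $g-1$, and a given surface has only finitely many of them.

\begin{prop}\label{P:Six}
In the strata with $R=2$ and $k\leq1$, the primitive codimension one invariant subvarieties whose generic surface is split are exactly the six loci of Theorem \ref{T:Full}.
\end{prop}

\begin{proof}
We first find normal forms. Given a split surface, set $\omega_0=\omega/(t^2-1)$. Its divisor is $2t^*(\infty)$, and the odd holomorphic forms are spanned by $\omega_0$ and $t^2\omega_0$.

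\head{Case 1: $k=1$.} Here $g=4$ and $t$ has degree three. The holomorphic forms are spanned by $\omega_0$, $t\omega_0$, $t^2\omega_0$ and $y\omega_0$, where $y$ has trace zero over $\bC(t)$. The function $y$ is unique up to scale, and it is odd because $R=2$. So it satisfies an equation \eqref{E:cubic}. This equation defines a curve of arithmetic genus four in $\bP(1,1,2)$, which is therefore smooth. After scaling $y$, we have $\omega=(t^2-1)dt/F_y$.

Conversely, every smooth curve \eqref{E:cubic} is split. Its stratum is $\cQ(2,2,2,-1^2)$, $\cQ(4,2,-1^2)$ or $\cQ(6,-1^2)$, according to the multiplicities of the roots of $y^3+a(1)y+b(1)$. These conditions define irreducible families of dimensions $6$, $5$ and $4$. Each lies in the closure of the previous one, and the general member of the last is smooth by Bertini's theorem. Each family has codimension one in its stratum.

\head{Case 2: $k=0$.} By Lemma \ref{L:Aut} we may assume that $C$ is a plane quartic. The even form $\phi=t\omega_0$ descends to $C$, and we take the corresponding line to be at infinity. Holomorphic quadratic differentials on $C$ are given by conics. Applying this to $(t^2\omega_0)^2$ and $\omega_0^2$ gives $t^2=P_1$ and $t^{-2}=P_2$ for polynomials of degree two. After scaling the coordinates, $\phi=dx/F_y$. Since $\omega=(t-1/t)\phi$, we obtain \eqref{E:quartic}.

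Conversely, on a smooth quartic \eqref{E:quartic} the line at infinity cuts out $D_1+D_2$, where the $D_i$ are disjoint divisors of degree two and $\dv P_1=2D_1-2D_2$. So $t=\sqrt{P_1}$ defines an unramified double cover, which is connected because $C$ is not hyperelliptic. The surface is split.

The conics $P_1=1$ and $P_2=1$ meet in a length four subscheme of the smooth curve $C$. For each partition of four, the pencils of conics with such a base scheme form one projective equivalence class.

For the partitions $(2,2)$ and $(4)$, the pencil is spanned by a conic and a double line. Completing the square gives an affine reflection that preserves the equations of both. It preserves $P_1$, $P_2$ and $q$, so these surfaces are pullbacks.

For the partitions $(1,1,1,1)$, $(2,1,1)$ and $(3,1)$, the pairs $(P_1,P_2)$ form irreducible families of dimensions $12$, $11$ and $10$, each in the closure of the previous one. In terms of $G_i=P_i-1$ the quartic is $G_1G_2+G_1+G_2=0$. Rescaling the $G_i$ and applying Bertini's theorem shows that the general member of each family is smooth. Dividing by the five-dimensional group of affine maps of determinant one gives loci of dimensions $7$, $6$ and $5$. They have codimension one in $\cQ(2,2,2,2)$, $\cQ(4,2,2)$ and $\cQ(6,2)$.

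\head{Invariance.} Let $\gamma$ be a path from $-1$ to $1$ in $\bP^1$. Since $t_*\omega$ is a holomorphic form on $\bP^1$, the integral of $\omega$ over the relative cycle $t^*\gamma$ vanishes. The boundary of this cycle is odd and nonzero. So we have a rational linear equation on periods that is non-trivial on $\ker p$.

Each of our six hypersurfaces thus lies locally in a countable union of rational hyperplanes. By the Baire category theorem it is locally a finite union of them, so it is invariant. (This is the criterion of \cite[Theorem 5.1]{MMW}.) It has rank two because the equation is non-trivial on $\ker p$.

\head{Primitivity.} Suppose that the generic surface is a pullback. Since the rank is two, all odd holomorphic forms are pulled back. Then so are $f=1/(t^2-1)$ and $q/df^2$, and two branches of $q/df^2$ as a function of $f$ coincide.

Near a zero of $q$ of order $2m$ we have $f=\zeta^{-m}$, and $q/df^2$ has order $4m+2$. This shows that all branches are distinct in $\cQ(6,2)$ and $\cQ(6,-1^2)$. Distinctness is an open condition on the parameters, so it holds generically in all six families.
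\end{proof}

\begin{lem}\label{L:CaseOne}
In the first case of Proposition \ref{P:Dichotomy}, $\cM$ is one of the six loci.
\end{lem}

\begin{proof}
Write $B=B(E)$, and let $d_0\geq r-1$ be the degree of $f$ on $B/J$. Since $dd_0\leq2r-k$ and $d\geq3$, we get $d_0=r-1$. So $B/J$ is rational. By Lemmas \ref{L:Descent} and \ref{L:AllOfL}, every odd holomorphic form has trace zero on $B$. So $B$ is rational too.

If $d$ is odd, then $J$ fixes a point of $X$ over each of its two fixed points on $B$, so $k\geq1$. This leaves $r=2$ and $(d,k)\in\{(3,1),(4,0)\}$. In both cases $f$ has degree $g-1$ on $C$, so its polar divisor on $X$ is $\dv\omega$.

Each form in $E$ is pulled back from a form on $B$ with at most simple poles, located at the poles of $f$. Since $E\neq0$, the function $f$ has two distinct poles on $B$, and $c=1$. An odd coordinate $t$ on $B$ taking the values $\pm1$ at these poles shows that the surface is split. Now apply Proposition \ref{P:Six}.
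\end{proof}

\subsection{The borderline cases}

It remains to prove the following.

\begin{prop}\label{P:Border}
The second case of Proposition \ref{P:Dichotomy} does not occur when $r=R$.
\end{prop}

In that case $U$ is nearly Lagrangian for several quadratic forms at once. We will show that this forces it to decompose, using the linear version of Kneser's theorem \cite[Theorem 3.3]{MZ}. For $b\subset Y$, let $U_b$ be the projection of $U$ to $\bC^b$. Write $U^2$ for the span of the coordinatewise products of pairs of vectors in $U$.

\begin{thm}[Mirandola--Z\'emor]\label{T:Kneser}
If a subspace $U\subset\bC^Y$ contains the constant vectors, then $Y$ has a partition into blocks $b$ such that $U^2=\bigoplus_bU_b^2$ and $\dim U_b^2\geq2\dim U_b-1$ for each $b$.
\end{thm}

\begin{proof}[Proof of Proposition \ref{P:Border}]
Suppose that the second case occurs, and set $\sigma=2-2\rho-\epsilon$. By \eqref{E:main} and Lemma \ref{L:Rel}, we have $k=0$, $|Y_0|\leq\sigma$, and
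\[
(r,\rho,\epsilon,c,\sigma)\in\{(2,1,0,3,0),\ (2,0,1,3,1),\ (2,0,2,2,0),\ (3,0,2,4,0)\}.
\]

Let $\eta$ be the two-torsion line bundle defining $X\to C$. By Riemann--Roch, a common zero of the odd holomorphic forms would give $\eta\sim x-x'$ for two points of $C$. Then $C$ would be hyperelliptic, contrary to Lemma \ref{L:Aut}. So the polar divisor of $f$ is $\dv\omega$. It follows that $f$ has degree $2r$ on $C$, that $w_y$ is the order of $df$ at $y$, and that $\sum w_y=2\dim U+\sigma$.

\begin{sublem}\label{SL:Y0}
$Y_0$ is empty.
\end{sublem}

\begin{proof}
We may assume that $\sigma=1$, so $c=3$ and $C$ has genus three. For $\beta\in E$, Lemma \ref{L:Iso} gives $f\beta=\beta'+dG$, with $\beta'\in E$ and $G$ odd. The form $G\omega$ is even and holomorphic. If $\beta\neq0$, then $f\beta$ has a multiple pole, so $G\neq0$. Hence every even holomorphic form arises in this way.

Over a point of $Y_0$, the form $df$ and all the forms $dG$ vanish. So the canonical map of $X$ is not an immersion, contradicting Lemma \ref{L:Aut}.
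\end{proof}

Take the partition given by Theorem \ref{T:Kneser}. For a block $b$, let $w_b$ be its total weight. Let $e_b$ be the rank of the map $E\to\bC^b$ given by the residues of $\omega\beta/df$. By Lemma \ref{L:Iso}, the image of this map annihilates $U_b^2$. So
\[
2\dim U_b\leq w_b-\sigma_b,\qquad\text{where}\quad\sigma_b=(w_b-|b|)+e_b-1 .
\]
By Sublemma \ref{SL:Y0}, $\sigma_b\geq0$. Summing over the blocks and using $\sigma\leq1$ gives
\[
U=\bigoplus_bU_b,\qquad\sum_b\sigma_b\leq\sigma .
\]

Let $E^b$ consist of the $\beta\in E$ for which $\beta/df$ is holomorphic over $b$. It has codimension at most $\sigma_b+1$. The intersection of all the $E^b$ is zero, because for $\beta$ in it the function $\beta/df$ is odd and holomorphic on $X$. Since $c>\sigma+1$, there are at least two blocks. In particular some block has $\sigma_b=0$.

\begin{sublem}\label{SL:Big}
Suppose that $\sigma_b=0$ and $\dim U_b\geq2$. Then $r=c=2$, and $f:B(E^b)\to\bP^1$ is a double cover with two branch points.
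\end{sublem}

\begin{proof}
Take a nonzero $\beta\in E^b$, and extend it to a section of $E$ with flat class. Consider the fiber of $(u_y)_{y\notin b}$ through our point. On this fiber $u$ has rank at least two, and the condition $\beta\in E^b$ is at most one equation. So there is a disk through our point to which Lemma \ref{L:Rigid} applies, and $B(\bC\beta)\neq X$.

There are only finitely many fields between $\bC(f)$ and $\bC(X)$, so it follows that $B=B(E^b)\neq X$. By Lemma \ref{L:Descent}, $X\to B$ has degree $d\geq3$. The forms in $E^b$ are determined by their residues at the poles of $f$ on $B$, and these poles form at most $2r/d$ orbits under $J$. So $c-1\leq2r/3$, which forces $r=c=2$ and $d=4$. Finally, $\omega$ and $f\omega$ have trace zero, so $B$ is rational.
\end{proof}

\begin{sublem}\label{SL:Fiber}
If $r=2$, then $U$ does not contain the indicator vector of a nonempty set $A\subset Y$ that lies in one fiber of $f$.
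\end{sublem}

\begin{proof}
Suppose that a vector field $v$ maps to such a vector, and let $\tau$ be the value of $f$ on $A$. By \eqref{E:local}, the odd form $(f-\tau)\partial_v\omega$ is holomorphic. So
\[
(f-\tau)\,\partial_v\omega=\big(a+a'(f-\tau)\big)\,\omega
\]
for scalars $a$ and $a'$. Evaluating at a point of $A$ where $f$ has local degree $d$ gives $a=1-1/d$. Evaluating at any other point of the fiber would give $a=0$. So $A$ is the whole fiber, and all its points have the same local degree $d\in\{2,4\}$.

Along an integral curve of $v$ we have $v(\tau)=1$. So the multivalued form $(f-\tau)^a\omega$ on $\bP^1$ is constant up to scale, and hence is unbranched at $\tau$ for general $\tau$. Going $d/2$ times around $\tau$ therefore changes the sheet of $C$ but only negates $\omega$. Thus $f$ and $q/df^2$ generate a proper subfield of $\bC(C)$, contradicting primitivity.
\end{proof}

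\head{Case 1: $r=2$.} Choose a block $b$ with $\sigma_b=0$. The space $U_b\subset U$ contains the restrictions of $1$ and $f$, so $\dim U_b\geq2$ by Sublemma \ref{SL:Fiber}. Sublemma \ref{SL:Big} gives $c=2$, and hence $\sigma=0$.

Take a nonzero $\beta\in E^b$ and a block $b'$ with $\beta\notin E^{b'}$. Since $\sigma_{b'}=0$ and $Y_0$ is empty, either $b'$ is a single point, or its points have weight one and $e_{b'}=1$. In both cases $\beta/df$ has a pole over every point of $b'$. So $f$ maps $b'$ into the two branch points of $B(E^b)$. A linear combination of $1$ and $f$ in $U_{b'}$ now contradicts Sublemma \ref{SL:Fiber}.

\head{Case 2: $r=3$.} Here $\sigma=0$. By Sublemma \ref{SL:Big}, every block has $\dim U_b=1$, and hence $w_b=2$. In particular, the map $\Phi:C\to\bP^2$ defined by $L$ is constant on blocks.

As $f$ varies in $L$, the forms $df$ move in a pencil. So some $y\in Y$ is a general point of $C$, and the fiber of $\Phi$ through $y$ consists of $\deg\Phi$ simple zeros of $df$. This fiber is a union of blocks, so $\deg\Phi$ is even. The image of $\Phi$ has degree $6/\deg\Phi\geq2$, so $\deg\Phi=2$.

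The deck involution of $\Phi$ preserves the polar divisor of $f$, and hence $\dv q$. It therefore multiplies $q$ by a constant and lifts to $X$. This contradicts Lemma \ref{L:Aut}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Full}]
Combine Section \ref{SS:Reduce}, Lemma \ref{L:CaseOne}, and Propositions \ref{P:Dichotomy}, \ref{P:Six} and \ref{P:Border}.
\end{proof}

\section{Triality}\label{S:Tri}

\subsection{Proof of Theorem \ref{T:Triality}}

Let $\cQ=\cQ(2,2,2,2)$. This stratum is connected \cite{La}, and has rank two and dimension eight. Choose $f$ so that $\omega$ and $f\omega$ span the odd holomorphic forms. Let $\cO\subset\cQ$ be the Zariski open set on which $f:C\to\bP^1$ has degree four and twelve distinct branch values.

\begin{lem}\label{L:Open}
$\cO$ is nonempty.
\end{lem}

\begin{proof}
Let $P_0,P_1,P_2$ be general quadratic forms in three variables. The equations
\[
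a^2=P_0,\qquad ab=P_1,\qquad b^2=P_2
\]
define a canonical curve $X\subset\bP^4$ of genus five. Negating $a$ and $b$ is a free involution, whose odd forms are spanned by $a$ and $b$. Take $\omega=a$ and $f=b/a$.

The fiber of $C$ over $\tau\in\bC$ is the intersection of the conics $P_1-\tau P_0$ and $P_2-\tau P_1$. The fiber over infinity is the transverse intersection of $P_0$ and $P_1$. Pairs of conics meeting in fewer than three points have codimension at least two. For each $\tau$, our pair is a surjective linear function of $(P_0,P_1,P_2)$. So for a general choice every fiber has at least three points.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Triality}]
Take a surface in $\cO$. Label the eight sheets of $f:X\to\bP^1$ by $\Lambda=\{\pm e_1,\dots,\pm e_4\}$, so that $J$ acts by negation. Let $\theta=(\omega_1,\dots,\omega_4)$ be the vector of branches of $\omega$ on the sheets $e_i$.

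Each local monodromy is the reflection in a root $e_i\pm e_j$ of $D_4$. Since $C$ is connected, we may change the signs of the labels so that the monodromy group contains the reflections in all the $e_i-e_j$. Since $X$ is connected, it also contains the reflection in some $e_i+e_j$. So it is the whole Weyl group.

Let $\Lambda'$ be the orbit of $\frac12(1,1,1,1)$, and let $X'\to\bP^1$ be the associated cover. Triality gives an isometry that preserves the roots and takes $\Lambda$ to $\Lambda'$. So $X'$ is connected of genus five, and negation defines a free involution of it. Define an odd form $\omega'$ on $X'$ by
\[
\omega'=\lambda'\cdot\theta\qquad\text{on the sheet }\lambda'\in\Lambda'.
\]
It is holomorphic because its local primitives are bounded, and it is nonzero because $\Lambda'$ spans.

The covers are unbranched over infinity, where every $\omega_i$ vanishes. So $\omega'$ vanishes at the eight points of the fiber $\Sigma'$ over infinity. As $X'$ has genus five, these zeros are simple and there are no others. Thus $(X',\omega')$ is the double cover of a surface in $\cQ$.

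The labelling gives finitely many choices of $(X',\omega')$. So the resulting pairs of surfaces form a constructible set of dimension eight in $\cQ\times\cQ$. Let $\Delta$ be a component of its closure that dominates the first factor.

The pairs $(\lambda,\lambda')\in\Lambda\times\Lambda'$ with $\lambda\cdot\lambda'=\frac12$ define a correspondence between $X$ and $X'$ that matches $\Sigma$ with $\Sigma'$. The four vectors $\lambda$ paired with a given $\lambda'$ sum to $2\lambda'$, so this correspondence takes $\omega$ to $2\omega'$. Hence $[\omega']=A[\omega]$ for a locally constant rational linear map $A$ between the odd relative cohomology groups. Exchanging the roles of $\Lambda$ and $\Lambda'$ shows that $A$ is invertible.

So $\Delta$ is linear in period coordinates, and is therefore invariant. It dominates both factors, and it is not a product because it has dimension eight.

Finally, identify $\ker p$ on each side with the odd functions on the eight zeros. The resulting $4\times4$ matrix of $A$ has all entries equal to $\pm\frac12$. If the two surfaces generically agreed up to rescaling, then $A$ would be a multiple of a map induced by a homeomorphism. This matrix would then be a multiple of a signed permutation matrix, which it is not.
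\end{proof}

\subsection{Open problems}

\begin{prob}
Classify the quasi-diagonals of rank two, and decide whether the Quasi-diagonal Conjecture holds in rank at least three.
\end{prob}

The proof of the Isotropy Lemma uses no lower bound on the rank beyond $r\geq2$, and it applies without change to strata of Abelian differentials.

\begin{prob}
Determine whether Lemma \ref{L:Iso} holds for products of arbitrarily many vectors in $U$. If it does, then for every $\beta\in E$ the quadratic differential $\omega\beta$ has trace zero under $f$.
\end{prob}

\end{document}
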